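\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ql}{\overline{\Q}_\ell}
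\newcommand{\Qp}{\overline{\Q}_p}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\et}{{\rm et}}
\newcommand{\mult}{{\rm mu}}

\title[Failure of purity up to isogeny]{Abelian schemes, Dieudonn\'e crystals and the failure of purity up to isogeny}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraic closure of $\F_p$, where $p$ is any prime. We construct a smooth projective surface $X$ over $k$ and an abelian scheme with infinite monodromy over the complement of one point of $X$, such that every abelian scheme over $X$ itself has finite monodromy. Hence Grothendieck's extension theorem for abelian schemes has no analogue in characteristic $p$, even if one allows isogenies, additional factors and finite \'etale covers. The same surface carries an $F$-isocrystal with slopes in $[0,1]$ which does not come from a $p$-divisible group, even locally, and it shows that the isogeny theorem of Katz for $F$-crystals on curves fails in dimension two. The surface is a cyclic cover of a contraction of supersingular curves on a blown-up quaternionic Shimura surface.
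\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $p$ be a prime, $k$ an algebraic closure of $\F_p$, and $\ell\neq p$ a second prime. Let $X$ be a smooth connected variety over $k$, and $A$ an abelian variety over its function field which has good reduction along every divisor of $X$. The $\ell$-adic local system and the $F$-isocrystal of $A$ then extend to the whole of $X$. The purpose of this paper is to decide whether they must come from an abelian scheme over $X$.\\

Over $\C$ this is the case. By a theorem of Grothendieck \cite[\S4]{Gr}, an abelian scheme over a dense open subset of a smooth complex variety extends as soon as its local system does. In characteristic $p$ this statement is known to be false, see \cite[\S4]{Gr} and \cite[\S6]{dJO}. The standard example is the pullback, along $\A^2\setminus\{0\}\to\PP^1$, of the pencil of supersingular abelian surfaces of Moret-Bailly \cite{MB81}. However, this family is isogenous to a constant one. Since the local system only sees the isogeny class, the example leaves the main point untouched.\\

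There is a parallel problem for crystals. The isogeny theorem of Katz \cite[Theorem 2.6.1]{Ka} asserts that, on a smooth curve, a $\sigma^a$-$F$-crystal whose Newton slopes are everywhere $\geq\lambda$ is isogenous to one whose $n$-th iterated Frobenius is divisible by $p^{\lfloor n\lambda\rfloor}$ for all $n$. Its method, together with de Jong's Dieudonn\'e theory \cite{dJ95}, shows that an $F$-isocrystal with slopes in $[0,1]$ on a smooth curve comes from a $p$-divisible group. In higher dimension the method produces reflexive lattices, so that the conclusions hold outside a closed subset of codimension two. See Crew \cite[Lemma 2.5.1]{Cr}, Kedlaya \cite[Remark 2.3]{KeN} and Krishnamoorthy--P\'al \cite{KP}. To our knowledge, the following has remained open.

\begin{question}\label{question}
Let $X$ and $A$ be as above, with $\dim X\geq2$.
\begin{enumerate}
\item Is $A$ isogenous to the generic fiber of an abelian scheme over $X$, or at least to a factor of one?
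\item Does every $F$-isocrystal on $X$ with slopes in $[0,1]$ come from a $p$-divisible group?
\item Does the isogeny theorem of Katz hold on $X$?
\end{enumerate}
\end{question}

We show that all three answers are negative, in every characteristic. Our main result concerns the first question.

\begin{theorem}[Proposition \ref{pi1}, Theorem \ref{global abelian}]\label{thm1}
There exist a smooth connected projective surface $X$ over $k$, a closed point $x\in X$ and an abelian scheme of relative dimension four over $X\setminus\{x\}$ with the following properties.
\begin{itemize}
\item[(i)] Its $\Ql$-local system extends to $X$ and has algebraic monodromy group $\SL_2\times\SL_2$.
\item[(ii)] Every abelian scheme over $X$, or over a connected finite \'etale cover of $X$, becomes isogenous to a constant one on a further finite \'etale cover.
\end{itemize}
\end{theorem}

Corlette and Simpson \cite{CS} proved that a rigid local system with Zariski dense monodromy in $\SL_2$ on a smooth complex projective variety comes from a family of abelian varieties over that variety. Krishnamoorthy and P\'al \cite{KP} conjecture an analogue for rank two local systems over finite fields, in which the family is only required to exist over a dense open subset. Theorem \ref{thm1} shows that this restriction is necessary.

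\begin{corollary}[Corollary \ref{rank two}]
In every characteristic $p$, there is a smooth projective surface over a finite field with a geometrically irreducible $\Ql$-local system of rank two which occurs in the cohomology of an abelian scheme over the complement of one point, but of no abelian scheme over the whole surface.
\end{corollary}

The other two questions are answered on the same surface.

\begin{theorem}[Corollary \ref{local isocrystal}, Theorem \ref{global BT}]
There is an $F$-isocrystal $E$ of rank four on $X$, with slopes in $[0,1]$ at every point, such that
\begin{itemize}
\item[(i)] for $r\geq1$, the $F$-isocrystal $E^{\oplus r}$ does not come from a $p$-divisible group on any open neighborhood of $x$;
\item[(ii)] $E$ is not a subquotient of the $F$-isocrystal of any $p$-divisible group over $X$ which is defined over a finite field.
\end{itemize}
\end{theorem}

\begin{theorem}[Theorem \ref{katz}]
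There exist an affine open neighborhood of $x$, an integer $\lambda>0$ and a $\sigma^2$-$F$-crystal of rank two on this neighborhood, with Newton slopes $\geq\lambda$ at every point, which is not isogenous to any $\sigma^2$-$F$-crystal whose Frobenius is divisible by $p^\lambda$.
\end{theorem}

Let us explain the idea. We place Moret-Bailly pencils inside a generically ordinary family, namely the universal family over a quaternionic Shimura surface $S$ at an inert prime, and then contract them. Because the Igusa cover of $S$ is connected, the $p$-divisible groups in the generic isogeny class are essentially the Frobenius pullbacks of the universal one. Each Frobenius pullback multiplies the degree of the Hodge bundle on a contracted curve by $p$. So this degree never becomes zero, as it would for a group extending over the contraction. This is the local obstruction. To exclude additional factors as well, we make the contraction smooth by a cyclic cover which does not change the fundamental group. The superrigidity theorem of Margulis then lists all local systems on $X$, and no new factor is available.\\

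The paper is organized as follows. Section 2 collects the results on crystals that we quote. In Section 3 we recall the geometry of the non-ordinary locus of $S$, and in Section 4 we construct $X$ and compute its fundamental group. Sections 5 and 6 are local at $x$: the former treats $p$-divisible groups and the latter the isogeny theorem. In Section 7 we prove the global statements.

\section{Preliminaries on crystals and $p$-divisible groups}
Put $W=W(k)$, and let $Y$ be a smooth connected variety over $k$ with function field $K$ and absolute Frobenius $F$. By an isocrystal we mean a coherent crystal on $Y/W$ up to isogeny. An $F$-isocrystal is an isocrystal $E$ with an isomorphism $\Phi:F^*E\to E$. This is the same as a convergent $F$-isocrystal \cite[Theorem 2.2]{KeN}. A \emph{locally free lattice} in $E$ is a locally free crystal $N$ with an isomorphism $N[1/p]\cong E$. Following Katz, a \emph{$\sigma^a$-$F$-crystal} is a locally free crystal $N$ with an isogeny $F^{a*}N\to N$.

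For a $p$-divisible group $\sH$ we write $\D(\sH)$ for its contravariant Dieudonn\'e crystal, $\omega_{\sH}$ for its Hodge bundle and $\sH^{(p^a)}$ for its pullback by $F^a$. We call $\sH$ constant if it is pulled back from $k$.

\begin{theorem}[de Jong]\label{de Jong}
Let $\sH$ and $\sH'$ be $p$-divisible groups over $Y$.
\begin{itemize}
\item[(i)] Every homomorphism $\sH_K\to\sH'_K$ extends uniquely over $Y$.
\item[(ii)] If $\D(\sH)[1/p]$ and $\D(\sH')[1/p]$ are isomorphic $F$-isocrystals, then $\sH$ and $\sH'$ are isogenous.
\end{itemize}
\end{theorem}

Part (i) is proved over discrete valuation rings in \cite{dJ98}. It follows over $Y$ because a map of vector bundles extends across a subset of codimension two. Part (ii) follows from the full faithfulness of $\D$, see \cite{dJ95}.

\begin{theorem}[{de Jong, Kedlaya, Shiho; see \cite[\S5]{KeN}}]\label{purity}
The restriction of $F$-isocrystals from $Y$ to a dense open subset is fully faithful. It is an equivalence if the complement has codimension at least two.
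\end{theorem}

We shall also use the following elementary fact.

\begin{lemma}\label{generic lattice}
Two locally free lattices in an isocrystal on $Y$ coincide if they have the same value on $W(\bar K)$.
\end{lemma}
\begin{proof}
Locally, let $\sR$ be a $p$-adically complete smooth lifting of the ring of functions, over which both lattices are free. A Frobenius lifting defines a map $\sR\to W(\bar K)$ which is injective modulo $p$. So an element of $\sR[1/p]$ whose image lies in $W(\bar K)$ belongs to $\sR$. Apply this to the transition matrix between bases of the two lattices and to its inverse.
\end{proof}

\section{Supersingular curves on a Shimura surface}
Choose a real quadratic field $L$ in which $p$ is inert, and a quaternion division algebra $D$ over $L$ which splits at $p$ and at both real places. Put $q=p^2$ and $\Z_q=\sO_L\otimes\Z_p$. Fix a maximal order $\sO_D$ and a PEL datum of type C on $D$ which is unramified at $p$. We consider the moduli scheme of abelian fourfolds with $\sO_D$-action, a prime-to-$p$ polarization and a neat prime-to-$p$ level structure \cite[\S5]{Kot}. It is smooth of relative dimension two over $W$, and it is projective since $D$ is a division algebra. Let $S/k$ be the special fiber of a connected component and $\sA\to S$ the universal abelian scheme.

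After an embedding $W\to\C$, the generic fiber of this component becomes the quotient of the product of two upper half planes by a torsion free arithmetic subgroup $\Gamma$ of the norm one group $D^1$. Specialization gives a homomorphism
\begin{equation}\label{specialization}
\Gamma\longrightarrow\pi_1(S)
\end{equation}
with dense image. The action of $D$ decomposes the local system $H^1(\sA/S,\Ql)$ as $(\LL_0\oplus\LL_1)^{\oplus2}$, where $\LL_0$ and $\LL_1$ restrict on $\Gamma$ to the two standard representations of $D^1\otimes\Ql\cong\SL_2\times\SL_2$. The group $\Gamma$ is Zariski dense in $\SL_2\times\SL_2$. The decomposition exists over a finite field of definition, and there the polarization gives $\det\LL_j\cong\Ql(-1)$.

Since $\sO_D\otimes\Z_p\cong M_2(\Z_q)$, we have $\sA[p^\infty]=\sG^2$, where $\sG$ is a principally polarized $p$-divisible group of height four and dimension two with an action of $\Z_q$. Its Dieudonn\'e crystal is a sum $M_0\oplus M_1$ of crystals of rank two, indexed by $\Z/2$, and $\Phi$ maps $F^*M_{i-1}$ to $M_i$. Let $(H_i,\nabla)$ be the value of $M_i$ on $S$ and $\omega_i\subset H_i$ the Hodge line bundle, so that $\omega_{\sG}=\omega_0\oplus\omega_1$. The polarization trivializes $\det H_i$. The line bundle $\omega_0\otimes\omega_1$ is ample, and the Kodaira--Spencer map is an isomorphism
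\begin{equation}\label{KS}
\omega_0^{\otimes2}\oplus\omega_1^{\otimes2}\cong\Omega^1_S.
\end{equation}
Frobenius and Verschiebung give an exact sequence of flat bundles
\begin{equation}\label{conjugate}
0\to F^*\omega_{i-1}^{-1}\to H_i\to F^*\omega_{i-1}\to0,
\end{equation}
whose outer terms carry their canonical connections. The composite $h_i:\omega_i\to F^*\omega_{i-1}$ is the $i$-th partial Hasse invariant. Let $Z_i$ be its zero scheme. The ordinary locus is the complement of $Z_0\cup Z_1$.

The next two lemmas are well known, see \cite{BG}, \cite{GO} and \cite{TX}. We include their short proofs.

\begin{lemma}\label{curves}
The schemes $Z_0$ and $Z_1$ are nonempty smooth curves which meet transversally. Every component $C$ of $Z_i$ is isomorphic to $\PP^1$, meets $Z_{i-1}$, and satisfies
$$
\omega_i\cdot C=p,\qquad \omega_{i-1}\cdot C=-1,\qquad C^2=-2p.
$$
\end{lemma}
\begin{proof}
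Locally, trivialize $F^*\omega_{i-1}$ by a horizontal section. Then (\ref{conjugate}) gives a horizontal surjection $\psi:H_i\to\sO_S$. If $e$ generates $\omega_i$, then $h_i=\psi(e)$ and $dh_i=\psi(\nabla e)$. At a zero of $h_i$, the kernel of $\psi$ is the fiber of $\omega_i$. So $dh_i$ spans the $i$-th summand of (\ref{KS}) at this point. This proves smoothness and transversality.

The class of $Z_i$ is $p\omega_{i-1}-\omega_i$. Hence $Z_0+Z_1$ is ample, and in particular nonempty. Let $C$ be a component of $Z_i$. By (\ref{conjugate}) we have $\omega_i|_C\cong F^*\omega_{i-1}^{-1}|_C$. So if $\omega_{i-1}\cdot C=-d$, then $\omega_i\cdot C=pd$, and $d>0$ by ampleness. Now
$$
C^2=Z_i\cdot C=-2pd,\qquad K_S\cdot C=2(p-1)d.
$$
By adjunction $2g(C)-2=-2d$, so that $d=1$ and $g(C)=0$. Finally $Z_{i-1}\cdot C=p^2+1>0$.
\end{proof}

On the ordinary locus, the Tate module of the \'etale part of $\sG$ is free of rank one over $\Z_q$. It defines a character $\chi$ of the fundamental group with values in $\Z_q^\times$. The polarization identifies this Tate module with the character group of the multiplicative part of $\sG$.

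\begin{lemma}\label{igusa}
The reduction of $\chi$ modulo $p$ maps the inertia group along any component of $Z_0$ onto $\F_q^\times$.
\end{lemma}
\begin{proof}
By means of $d\log$, the character group modulo $p$ is the \'etale sheaf of pairs $(w_0,w_1)\in\omega_0\oplus\omega_1$ with $h_i(w_i)=w_{i-1}^p$ for both $i$. Eliminating $w_1$, we see that its nonzero sections form the Kummer cover $w_0^{q-1}=h_0h_1^p$. This cover is totally ramified along $Z_0$, since $h_0$ has simple zeros.
\end{proof}

\section{Construction of the surface}
By Lemma \ref{curves} we can choose components $C_0\subset Z_0$ and $C_1\subset Z_1$ which meet. The construction has three steps.\\

{\itshape Step 1.} Blow up all points of $C_0\cap C_1$ except one. Then blow up one or more other points of $C_0$, and call the resulting surface $T$. We keep the names $C_0$ and $C_1$ for the strict transforms. They meet transversally in a single point. Put $n_i=-C_i^2\geq2p$, the self-intersection being taken on $T$. We choose the number of blown-up points so that $p$ divides $n_0$. Then
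$$
m:=n_0n_1-1
$$
is prime to $p$. Let $R\cong\PP^1$ be the exceptional curve of the last blow-up. It meets $C_0$ transversally in one point and is disjoint from $C_1$. This curve will serve to control the fundamental group.\\

{\itshape Step 2.} By \cite{Ar}, the chain $C_0\cup C_1$ is contracted by a morphism $\gamma:T\to T'$ to a point $t$ of a normal projective surface. A singularity whose minimal resolution is a chain of smooth rational curves is a cyclic quotient singularity, in any characteristic, of order equal to the absolute value of the determinant of the chain (see \cite[\S3.3]{Ko}). Thus $T'$ is formally isomorphic at $t$ to $\A^2/\mu_m$, where $\mu_m$ acts freely outside the origin. The class group of this singularity is cyclic of order $m$. For $R'=\gamma(R)$, intersecting with $C_0$ and $C_1$ gives
\begin{equation}\label{pullback}
\gamma^*(mR')=mR+n_1C_0+C_1.
\end{equation}
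So $jR'$ is not Cartier for $0<j<m$, and $R'$ generates the local class group.\\

{\itshape Step 3.} Let $\Delta$ be the sum of $R'$ and a Cartier divisor which is so ample that $m\Delta$ is very ample. A general member $\Sigma\in|m\Delta|$ is a smooth connected curve which avoids $t$, and its image in $S$ is a curve meeting the ordinary locus. Let
$$
X=\Spec_{T'}\bigoplus_{j=0}^{m-1}\sO_{T'}(-j\Delta)
$$
be the cyclic cover defined by $\Sigma$. Over $T'\setminus\{t\}$ it is a cyclic cover of degree prime to $p$ with smooth branch curve. Formally at $t$, it is the cover attached to a generator of the class group, that is, $\A^2\to\A^2/\mu_m$. Hence $X$ is a smooth connected projective surface, and there is a single point $x\in X$ over $t$. The group $\mu_m$ fixes $x$, fixes pointwise the ramification curve $\Sigma_X\cong\Sigma$, and acts freely elsewhere.\\

Put $X^\circ=X\setminus\{x\}$. Since $T'\setminus\{t\}=T\setminus(C_0\cup C_1)$, we obtain morphisms
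$$
f:X^\circ\longrightarrow T\longrightarrow S.
$$
The abelian scheme of Theorem \ref{thm1} is $f^*\sA$. Choose a sequence of blow-ups $b:\tilde X\to X$ over $x$ such that $X^\circ\to T$ extends to $\tilde X$, and let $\tilde f:\tilde X\to S$ be the extension of $f$. As $\tilde X\to T$ is surjective, there are irreducible curves
\begin{equation}\label{exceptional}
e_0,e_1\subset b^{-1}(x)\qquad\text{with}\qquad\tilde f(e_i)=C_i.
\end{equation}

By Zariski--Nagata purity, $\pi_1(X^\circ)=\pi_1(X)$. The use of an ample ramification curve in the next proof is classical, compare Nori \cite{No}.

\begin{proposition}\label{pi1}
The morphism $f$ induces an isomorphism $\pi_1(X)\cong\pi_1(S)$. In particular, the local system of $f^*\sA$ extends to $X$ and has algebraic monodromy group $\SL_2\times\SL_2$.
\end{proposition}
\begin{proof}
The extension $k(X)/k(S)$ is totally ramified along $\Sigma$, so it is linearly disjoint from the function field of any connected \'etale cover of $S$. This gives surjectivity.

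For injectivity, we show that every finite \'etale cover $X'\to X$ descends to a finite \'etale cover of $T'$. This suffices, because one can pull back the latter to $T$, and $\pi_1(T)=\pi_1(S)$.

The curve $\Sigma_X$ is ample, so its preimage in any connected \'etale cover of $X$ is connected. Hence the restriction of finite \'etale covers from $X$ to $\Sigma_X$ is fully faithful. As $\mu_m$ acts trivially on $\Sigma_X$, its action on $X$ lifts uniquely to an action on $X'$ which is trivial over $\Sigma_X$. An equivariant finite \'etale cover descends to a finite \'etale cover of the quotient wherever the stabilizers act trivially on the fibers. So $X'$ descends to a finite \'etale cover $Y$ of $T\setminus(C_0\cup C_1)$, and it remains to prove that $\mu_m$ acts trivially on the fiber $I$ of $X'$ over $x$.

Over the henselization of $X$ at $x$, the cover $X'$ is equivariantly isomorphic to the constant cover with fiber $I$. So over the punctured henselization of $T'$ at $t$, the cover $Y$ is the twist of $I$ by the $\mu_m$-torsor $X^\circ$. Let $v$ be a local equation of $C_0$ at the point $R\cap C_0$. By (\ref{pullback}), the torsor is given near this point by an $m$-th root of $v^{n_1}$ times a unit. Since $n_1$ is prime to $m$, its restriction to $R$ is totally ramified there.

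Consequently, the restriction of $Y$ to $R\setminus C_0\cong\A^1$ is a finite \'etale cover which is tame at infinity, and its inertia group at infinity is the image of $\mu_m$ in the permutation group of $I$. A tame cover of $\A^1$ is trivial. Hence $\mu_m$ acts trivially on $I$.
\end{proof}

\begin{corollary}\label{big image}
Let $X'\to X$ be a connected finite \'etale cover with function field $K$. Then the image of $\Aut(\bar K/K)$ under $\chi$ contains the group $\mu_{q-1}\subset\Z_q^\times$.
\end{corollary}
\begin{proof}
Let $S'\to S$ be the corresponding \'etale cover. By Lemma \ref{igusa}, the reduction of $\chi$ cuts out an extension of $k(S')$ with group $\F_q^\times$. This extension is unramified above $\Sigma$, whereas $K/k(S')$ is totally ramified there. So the two are linearly disjoint, and the image in question maps onto $\F_q^\times$. Being closed, it contains the Teichm\"uller representatives $\lim_n u^{q^n}$ of its elements $u$.
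\end{proof}

Finally, by Theorem \ref{purity}, the $F$-isocrystal $f^*\D(\sG)[1/p]$ extends, together with its $\Z_q$-action, to an $F$-isocrystal
$$
E=E_0\oplus E_1
$$
on $X$, and $b^*E\cong\tilde f^*\D(\sG)[1/p]$. In particular, the slopes of $E$ lie in $[0,1]$ at every point of $X$, including $x$.

\section{Local obstruction for $p$-divisible groups}
In this section $X'\to X$ is a connected finite \'etale cover with function field $K$, and $\sG_K$ is the pullback of $\sG$ to $K$. We first describe its isogeny class.

\begin{proposition}\label{factor}
Let $\sH$ be a $p$-divisible group over $K$ which is isogenous to $\sG_K^r\times\sH_0$, where $r\geq1$ and $\sH_0$ is constant. Then there are integers $a,n\geq0$ such that $\sG_K^{(p^a)}$ is a direct factor of $\sH^{(p^n)}$.
\end{proposition}
\begin{proof}
For a $p$-divisible group $\sH'$ over $K$, consider the $\Aut(\bar K/K)$-modules
$$
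\Lambda^{\et}(\sH')=\Hom_{\bar K}(\Q_p/\Z_p,\sH'),\qquad\Lambda^{\mult}(\sH')=\Hom_{\bar K}(\mu_{p^\infty},\sH').
$$
Whether a quasi-homomorphism is a homomorphism can be tested over $\bar K$. There every $p$-divisible group is functorially the product of its \'etale, multiplicative and local-local parts. So a quasi-homomorphism with ordinary source or target is a homomorphism if and only if it respects $\Lambda^{\et}$ and $\Lambda^{\mult}$. Moreover, if we identify the rational modules by the relative Frobenius $\sH'\to\sH'^{(p)}$, then
\begin{equation}\label{twist}
\Lambda^{\et}(\sH'^{(p)})=\Lambda^{\et}(\sH'),\qquad\Lambda^{\mult}(\sH'^{(p)})=p^{-1}\Lambda^{\mult}(\sH').
\end{equation}

The Galois group acts on $\Lambda^{\et}(\sG_K)$ by $\chi$, on $\Lambda^{\mult}(\sG_K)$ by $\chi^{-1}$, and trivially on both modules of $\sH_0$. The elements $(\zeta,1)$ with $\zeta\in\mu_{q-1}$ span $\Z_q\times\Z_p$ over $\Z_p$. Indeed, their sum is $(0,q-1)$, and $\mu_{q-1}$ spans $\Z_q$. Put $\Q_q=\Z_q[1/p]$. By Corollary \ref{big image}, the given isogeny therefore identifies
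\begin{align*}
\Lambda^{\et}(\sH)&=\big(P\otimes_{\Z_q}\Lambda^{\et}(\sG_K)\big)\oplus Q,\\
\Lambda^{\mult}(\sH)&=\big(P'\otimes_{\Z_q}\Lambda^{\mult}(\sG_K)\big)\oplus Q',
\end{align*}
where $P$ and $P'$ are $\Z_q$-lattices in $\Q_q^r$, and $Q$ and $Q'$ are lattices in the rational modules of $\sH_0$. By the theory of elementary divisors, there are a basis $\epsilon_1,\dots,\epsilon_r$ of $P$ and integers $a_j$ such that the $p^{-a_j}\epsilon_j$ form a basis of $P'$. Choose $n\geq0$ with $a:=a_1+n\geq0$.

The vector $\epsilon_1$ and the first coordinate function of this basis define quasi-homomorphisms $\sG_K\to\sH$ and $\sH\to\sG_K$ over $K$, whose composite is the identity of $\sG_K$. By means of the relative Frobenius isogenies, they give quasi-homomorphisms
$$
\iota:\sG_K^{(p^a)}\to\sH^{(p^n)},\qquad\rho:\sH^{(p^n)}\to\sG_K^{(p^a)},\qquad\rho\circ\iota=1.
$$
By (\ref{twist}), both respect $\Lambda^{\et}$ and $\Lambda^{\mult}$. So they are homomorphisms.
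\end{proof}

\begin{theorem}\label{local}
Let $U\subset X'$ be an open subset containing a point over $x$. There is no $p$-divisible group over $U$ whose generic fiber is isogenous to $\sG_K^r\times\sH_0$ with $r\geq1$ and $\sH_0$ constant.
\end{theorem}
\begin{proof}
Suppose that $\sH$ is one. Both $\sH$ and $\sG$ pull back to the smooth connected surface $\tilde U=U\times_X\tilde X$. By Proposition \ref{factor} and Theorem \ref{de Jong} (i), the pullback of $\sG^{(p^a)}$ is a direct factor of the pullback of $\sH^{(p^n)}$ over all of $\tilde U$. The same then holds for their Hodge bundles.

The surface $\tilde U$ contains a copy of the complete curve $e_0$ of (\ref{exceptional}). This curve maps to a point of $U$, so the Hodge bundle of $\sH^{(p^n)}$ is trivial on it. On the other hand, the Hodge bundle of $\sG^{(p^a)}$ contains the pullback of $\omega_0^{\otimes p^a}$. This line bundle has positive degree on $e_0$, because $\omega_0\cdot C_0=p$. A trivial bundle has no line subbundle of positive degree, a contradiction.
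\end{proof}

Combining this with Theorem \ref{de Jong} (ii), we obtain the following

\begin{corollary}\label{local isocrystal}
Let $U\subset X$ be an open neighborhood of $x$ and $r\geq1$. There is no $p$-divisible group $\sH$ over $U$ with $\D(\sH)[1/p]\cong E^{\oplus r}|_U$.
\end{corollary}

\section{Isogeny theorem in dimension two}
The isocrystal $E_0$ has rank two, and $\Phi^2$ is an isomorphism $F^{2*}E_0\cong E_0$ whose slopes lie in $[0,2]$ at every point. The next proposition is the reason for contracting two curves in Section 4 rather than one.

\begin{proposition}\label{stable lattice}
Let $U$ be an open neighborhood of $x$. There is no locally free lattice $N$ in $E_0|_U$ with $\Phi^2(F^{2*}N)\subset N$.
\end{proposition}
\begin{proof}
Let $K=k(X)$. Since $\sG_K$ is ordinary, the value of $M_0$ on $W(\bar K)$ is a sum $P\oplus P'$ of two modules of rank one, on which $\Phi^2$ has slopes $0$ and $2$. For $n\geq0$, consider the locally free lattice
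$$
M^{[n]}=\Phi^n(F^{n*}\tilde f^*M_n)
$$
in $b^*E_0$, where the index of $M_n$ is read modulo two. Its value on $W(\bar K)$ is $P\oplus p^nP'$.

Suppose that $N$ exists. Its value on $W(\bar K)$ is the direct sum of a part on which $\Phi^2$ is bijective and a part on which it is topologically nilpotent. So it equals $p^cP\oplus p^{c'}P'$ for some integers $c$ and $c'$. Choose $j\geq0$ such that $n:=c'-c+2j\geq0$. Then
$$
N'=p^{-c}\,\Phi^{2j}(F^{2j*}N)
$$
is a locally free lattice on $U$ with value $P\oplus p^nP'$. By Lemma \ref{generic lattice}, we have $b^*N'=M^{[n]}$ on $b^{-1}(U)$. Reducing modulo $p$, we find that the vector bundle $F^{n*}\tilde f^*H_n$ is trivial on $b^{-1}(x)$, and in particular on the curve $e_n$. But it contains the line subbundle $F^{n*}\tilde f^*\omega_n$, which has positive degree on $e_n$ because $\omega_n\cdot C_n=p$. This is a contradiction.
\end{proof}

To state this in the terms of Katz, we need a locally free lattice to begin with.

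\begin{lemma}\label{some lattice}
The isocrystal $E_0$ has a locally free lattice on some affine open neighborhood of $x$.
\end{lemma}
\begin{proof}
Let $\sR$ be a $p$-adically complete smooth lifting of the ring of an affine neighborhood, with a Frobenius lifting, and let $\mathfrak m\subset\sR$ be the maximal ideal of $x$. The value of $E_0$ is a projective $\sR[1/p]$-module with connection. By a theorem of Gabber (see \cite{Sw}), finite projective modules are free over the ring obtained from a three-dimensional regular local ring by inverting a regular parameter. We apply this to $\sR_{\mathfrak m}[1/p]$. After shrinking the neighborhood, the value of $E_0$ has a basis.

For some $j$, the connection matrix in this basis becomes integral after multiplication by $p^j$. The differential of the Frobenius lifting is divisible by $p$. So for even $n>j$, the connection matrix of the pulled-back basis of $F^{n*}E_0\cong E_0$ is integral and divisible by $p$. The free $\sR$-module spanned by this basis has a topologically quasi-nilpotent connection, and thus defines a locally free crystal.
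\end{proof}

\begin{theorem}\label{katz}
Let $N$ be a lattice as in Lemma \ref{some lattice}, and let $\lambda>0$ be an integer with $p^\lambda\Phi^2(F^{2*}N)\subset N$. Then $(N,p^\lambda\Phi^2)$ is a $\sigma^2$-$F$-crystal with Newton slopes $\geq\lambda$ at every point. On no open neighborhood of $x$ is it isogenous to a $\sigma^2$-$F$-crystal whose Frobenius is divisible by $p^\lambda$.
\end{theorem}
\begin{proof}
The slopes lie in $[\lambda,\lambda+2]$. An isogenous crystal with Frobenius divisible by $p^\lambda$ would be a locally free lattice in $E_0$ stable under $\Phi^2$. This is excluded by Proposition \ref{stable lattice}.
\end{proof}

\section{Rigidity theorem for abelian schemes}
By Proposition \ref{pi1}, we may regard $\LL_0$ and $\LL_1$ as local systems on $X$. For $i,j\geq0$ put
$$
\LL(i,j)=\Sym^i\LL_0\otimes\Sym^j\LL_1.
$$
Since the monodromy group $\SL_2\times\SL_2$ is connected, these local systems are irreducible and pairwise non-isomorphic on every connected finite \'etale cover of $X$.

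\begin{lemma}\label{superrigid}
Let $\V$ be a $\Ql$-local system on a connected finite \'etale cover $X'$ of $X$. Then $\V$ becomes a direct sum of local systems $\LL(i,j)$ on a finite \'etale cover of $X'$. Moreover $H^1(X',\V)=0$.
\end{lemma}
\begin{proof}
By Proposition \ref{pi1} and (\ref{specialization}), a subgroup $\Gamma'\subset\Gamma$ of finite index maps to $\pi_1(X')$ with dense image. The group $D^1$ is simply connected and absolutely almost simple over $L$, and its total real rank is two. So by the superrigidity theorem of Margulis \cite[Chapter VIII, Theorem B]{Ma}, every finite dimensional representation of $\Gamma'$ in characteristic zero agrees on a subgroup of finite index with an algebraic representation of the restriction of scalars of $D^1$ to $\Q$. Thus $\V$ agrees with a direct sum of local systems $\LL(i,j)$ on a subgroup $\Gamma''\subset\Gamma'$ of finite index. By continuity they agree on the closure of the image of $\Gamma''$, which is an open subgroup of $\pi_1(X')$.

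It follows that every local system on $X'$ is semisimple. In particular every extension of $\Ql$ by $\V$ splits, which is the second assertion.
\end{proof}

Now we can finish the proof of Theorem \ref{thm1}.

\begin{theorem}\label{global abelian}
Let $\sB$ be an abelian scheme over a connected finite \'etale cover $X'$ of $X$. Then $\sB$ becomes isogenous to a constant abelian scheme on a finite \'etale cover of $X'$.
\end{theorem}
\begin{proof}
Replacing $X'$ by a cover, we may assume that the local system of $\sB$ is a sum of local systems $\LL(i,j)$. Put $K=k(X')$ and let $A$ be the pullback of $\sA$ to $K$. The commutant of the monodromy on $(\LL_0\oplus\LL_1)^{\oplus2}$ has dimension $8=\dim_\Q D$. Hence $\End(A)\otimes\Q=D$, and $A$ is simple.

Let $B$ be a simple isogeny factor of $\sB_K$. We claim that $B$ is isogenous to $A$ or to a constant abelian variety. Choose a finite field $\F$ over which all these data are defined, and such that $X'$ has an $\F$-point $y$ which lies over $X^\circ$ and maps to the ordinary locus of $S$. Over $\F$ we have
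$$
H^1(B,\Ql)=\bigoplus_{i,j}\LL(i,j)\otimes V_{ij},
$$
where the multiplicity spaces $V_{ij}$ are representations of $\Gal(k/\F)$. We shall use the Tate conjecture for homomorphisms of abelian varieties over finitely generated fields of characteristic $p$, due to Zarhin and Mori (\cite{Za}, \cite[Chapter XII]{MB85}).

If only $V_{00}$ is nonzero, then $B$ has the same Galois representation as the constant abelian variety defined by the corresponding factor of $\sB_y$. So the two are isogenous.

Otherwise, let $w$ be an eigenvalue of Frobenius on some $V_{ij}$ with $i+j>0$. It is an algebraic number. Let $v$ be any $p$-adic valuation of $\overline{\Q}$, normalized by $v(\#\F)=1$. As $\sA$ is ordinary at the image of $y$, and $\LL_0$ and $\LL_1$ have determinant $\Ql(-1)$, the Frobenius at $y$ has eigenvalues of valuations $0$ and $1$ on each of them. So it has eigenvalues of valuations $v(w)$ and $v(w)+i+j$ on $H^1(B,\Ql)$. Both numbers lie in $[0,1]$. This forces $i+j=1$ and $v(w)=0$.

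Thus $w$ is a quotient of two Weil $\#\F$-numbers of weight one, and it is a unit at all places above $p$. It is then a unit at all finite places, and all its archimedean absolute values are one. By Kronecker's theorem it is a root of unity. After enlarging $\F$ we have $w=1$, and there is a nonzero Galois equivariant map $H^1(A,\Ql)\to H^1(B,\Ql)$. Hence $\Hom(B,A)\neq0$, and the claim follows.

Therefore $\sB_K$ is isogenous to $A^r\times B_0$ with $B_0$ constant. The $p$-divisible group $\sB[p^\infty]$ is defined over all of $X'$, and its generic fiber is isogenous to $\sG_K^{2r}\times B_0[p^\infty]$. Theorem \ref{local} gives $r=0$. Finally, an isogeny between the generic fibers of two abelian schemes over $X'$ extends over $X'$.
\end{proof}

\begin{corollary}\label{rank two}
The local system $\LL_0$ is defined on a model of $X$ over a finite field, and it is a direct summand of $H^1(f^*\sA/X^\circ,\Ql)$ over $X^\circ$. It is not a subquotient of the cohomology, in any degree, of an abelian scheme over $X$.
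\end{corollary}
\begin{proof}
The first statement holds by construction and Zariski--Nagata purity. The second holds because $\LL_0$ has infinite geometric monodromy, while by Theorem \ref{global abelian} the cohomology of an abelian scheme over $X$ has finite geometric monodromy.
\end{proof}

The same rigidity holds for $p$-divisible groups. Here the theory of companions takes the place of the Tate conjecture. Fix an isomorphism $\Qp\cong\Ql$, and let $Y$ be a smooth projective variety over a field with $p^n$ elements. We consider convergent isocrystals on $Y$ with coefficients in $\Qp$ and a Frobenius structure for $F^n$, and we use three facts about them.
\begin{itemize}
\item[(a)] Each of them has a \emph{companion}, that is, a semisimple lisse Weil $\Ql$-sheaf with the same characteristic polynomials of Frobenius at all closed points (\cite{AE}, \cite{KeC}).
\item[(b)] Each of them is determined up to semisimplification by these polynomials \cite[Appendix A]{Ab}.
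\item[(c)] For a pure object, the geometric cohomology groups have the same dimensions as those of its companion. Indeed, in both theories $H^i$ is pure, of weight $i$ plus that of the coefficients (\cite{De}, \cite{KeW}, and Poincar\'e duality). So the dimensions can be read from the common $L$-function.
\end{itemize}

\begin{theorem}\label{global BT}
Let $\sH$ be a $p$-divisible group over a connected finite \'etale cover $X'$ of $X$, and assume that it is defined over a finite field. Then $\sH$ becomes isogenous to a constant $p$-divisible group on a finite \'etale cover of $X'$. In particular, $E$ is not a subquotient of $\D(\sH)[1/p]$.
\end{theorem}
\begin{proof}
Put $\sE=\D(\sH)[1/p]$. Choose a finite field of definition with $p^n$ elements, $n$ even, and regard $\sE$, $E_0$ and $E_1$ as objects of the above kind. The crystalline and $\ell$-adic cohomology of the fibers of $\sA$ have the same characteristic polynomials. So the companion of $E_0\oplus E_1$ is $\LL_0\oplus\LL_1$. After renumbering the $\LL_i$, we may assume that $\LL_i$ is the companion of $E_i$. In particular $E_i$ is irreducible.

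Apply Lemma \ref{superrigid} to the companion of $\sE$. After replacing $X'$ by a cover and enlarging the finite field, this companion is a sum of constant twists of local systems $\LL(i,j)$. The slopes of $\sE$ lie in $[0,1]$. So only the pairs with $i+j\leq1$ occur, by the computation at an ordinary point in the previous proof. By (b), every irreducible constituent of $\sE$ is a constant twist of $E_0$, of $E_1$ or of the trivial isocrystal $\sO$.

Let $E'$ and $E''$ be two of these three objects. By (c) and Lemma \ref{superrigid}, we have $H^1(X',E'^\vee\otimes E'')=0$, while $H^0(X',E'^\vee\otimes E'')$ has dimension one if $E'=E''$ and vanishes otherwise. So there are no nontrivial extensions between the underlying isocrystals. It follows that the evaluation map
$$
(E_0\otimes V_0)\oplus(E_1\otimes V_1)\oplus(\sO\otimes V)\longrightarrow\sE
$$
is an isomorphism, where $V_i=\Hom(E_i,\sE)$ and $V=\Hom(\sO,\sE)$ are the spaces of morphisms of isocrystals without Frobenius. This holds with coefficients in $\Qp$, hence with the original coefficients, and hence over $k$. From now on we work over $k$.

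The Frobenius structures of $E$ and $\sE$ induce semilinear bijections $\Phi$ on $V$ and on $V_0\oplus V_1$, the latter interchanging the two summands. The evaluation map is compatible with them. Let $s$ be a slope of $\Phi^2$ on $V_0$. At an ordinary point, $s$ and $s+2$ are slopes of $\Phi^2$ on $\sE$. They lie in $[0,2]$, so $s=0$. Therefore $V_0$ has a basis fixed by $\Phi^2$, and $\sE$ is the sum of $E^{\oplus r}$ and a constant $F$-isocrystal, where $r=\dim V_0$. The constant summand has slopes in $[0,1]$, so it comes from a $p$-divisible group $\sH_0$ over $k$.

By Theorem \ref{de Jong} (ii), the generic fiber of $\sH$ is isogenous to $\sG_K^r\times\sH_0$, where $K=k(X')$. Theorem \ref{local} gives $r=0$, and then $\sH$ is isogenous to $\sH_0$ over $X'$. The last assertion follows because the Newton polygon of $E$ is not constant.
\end{proof}

\begin{remark}
The obstruction is not birationally invariant, since $f^*\sA$ extends over the blow-up $\tilde X$. Our arguments use the \'etaleness of $X'\to X$ in both Corollary \ref{big image} and Lemma \ref{superrigid}, and we make no claim about arbitrary ramified finite covers. We also do not know whether $\LL_0$ occurs in the cohomology of some smooth proper family over the whole of $X$.
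\end{remark}

\end{document}
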